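\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} --- #2\par\noindent}

\title{Explicit quadratic maps with infinitely many attractors\\ or a wandering domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth map can have infinitely many attractors, but the classical constructions rely on a limiting process that does not reveal the coefficients of the map. Here we write down a quadratic endomorphism of the projective plane, with rational coefficients, that has an asymptotically stable periodic solution of period $3k+23$ for every $k \ge 0$. It is the discrete-time replicator map of a rock--paper--scissors game. A second choice of rational coefficients produces a wandering Fatou component. Both phenomena persist on open subsets of a three-parameter algebraic family, and both also occur for polynomial maps with rational coefficients. We then show that, among smooth maps preserving the edges of a triangle, infinite coexistence occurs with codimension one, and that $K$ attractors coexist within a distance of order $1/K$ from the critical hypersurface. The proofs require no numerical computation.
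\end{abstract}

\section{Introduction}

When attractors coexist, the eventual state of a system is decided by its initial state. Newhouse \cite{Ne74,Ne79} discovered that near a dissipative homoclinic tangency there are maps with infinitely many attractors. The phenomenon has since been found for holomorphic maps \cite{Bu97,Ga98}, along codimension-two laminations \cite{BMP,MPT}, and at every parameter value of certain locally generic families \cite{Be16}. These constructions add attractors one at a time, through ever smaller perturbations. They do not exhibit a particular map, and they cannot tell whether a countable class, such as maps with rational coefficients, contains an example.

In this paper we give explicit examples in a standard model of population dynamics. We first review the results closest to ours.

\subsection{Globally resonant homoclinic tangencies}

Muni, McLachlan and Simpson \cite{Mu22,MMS21} showed that a planar map can have infinitely many stable single-round periodic solutions at one homoclinic tangency. The saddle must be neutral and the reinjection must satisfy a global resonance condition. The codimension is three or four, depending on orientation. In a generic direction of parameter space, $K$ of the solutions survive on an interval of length of order $|\lambda|^{2K}$, where $\lambda$ is the stable eigenvalue \cite{MMS22}. Related resonances occur for area-preserving maps \cite{GoSh05} and reversible maps \cite{DGGL}.

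The final chapter of Muni's thesis \cite{Mu22} asks for infinite coexistence to be identified in a previously studied prototypical map. Theorem~\ref{th:explicit} does this, with a heteroclinic cycle in place of the tangency.

\subsection{The piecewise-smooth case}

Explicit examples are available when the map is defined by different formulas in different regions. See \cite{GaTr83}, the $C^1$ example of \cite{MMS21}, and the piecewise-linear examples of \cite{Si14}. In these the invariant manifolds can be computed because the pieces are simple.

\subsection{The holomorphic case}

A rational map of one complex variable has finitely many attracting cycles, by Fatou's theorem, and no wandering Fatou component, by Sullivan's theorem \cite{Su85}. In two variables, wandering components were first constructed in \cite{ABDPR}, using parabolic implosion. Berger and Biebler \cite{BeBi23} found them for H\'enon maps through an infinite sequence of perturbations. Astorg and Boc Thaler \cite{AsBo} gave explicit quadratic examples, in which one coefficient is $\frac14 + \pi^2/(\ln \alpha)^2$ with $\alpha$ a Pisot number.

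We know of no published endomorphism of $\PP^2(\C)$ with algebraic coefficients that has been shown to have either infinitely many attracting cycles or a wandering component. Theorem~\ref{th:explicit} provides both kinds of example over $\mathbb{Q}$, in the smallest possible dimension and degree.

\subsection{Heteroclinic cycles}

In population models extinct species remain extinct, and this makes heteroclinic cycles robust \cite{HoSi98}. The stability theory of the discrete-time rock--paper--scissors game is treated in \cite{HoSi98,We91}. Numerical and asymptotic evidence for infinitely many attractors near heteroclinic networks of higher-dimensional systems was given by Chawanya \cite{Ch96} and by Ashwin, Rucklidge and Sturman \cite{ARS02}. The phase resetting of \cite{ARS02} is a precursor of the loss of memory used below.

We use two further known ideas. Replacing a sum of exponentials by its largest term is the tropical, or ultradiscrete, limit \cite{TTMS96}. The orbits in our wandering component are attracting analogues of Chirikov's accelerator modes \cite{Ch79}.

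\subsection{Overview}

The results are stated in \S\ref{sec:main}. In \S\ref{sec:PWL} we approximate the map by a piecewise-linear map and compute one of its orbits for each example. In \S\ref{sec:return} we use this orbit to construct infinitely many contracting return maps. The theorems are proved in \S\ref{sec:proofs}, and \S\ref{sec:conc} gives conclusions and open problems.

\section{Main results}
\label{sec:main}

\subsection{The replicator map}

Let $\Delta = \{ x \in \R^3 \mid x_i \ge 0,\ x_1+x_2+x_3 = 1\}$, with vertices $\be_1,\be_2,\be_3$. Coordinate indices are taken modulo $3$. The replicator map of a positive payoff matrix $A$ is $x_i \mapsto x_i (Ax)_i / (x^{\sf T} A x)$. We consider
\begin{equation}
A = \begin{bmatrix} 1 & 1/a & a \\ b & 1 & 1/b \\ 1/c & c & 1 \end{bmatrix}.
\label{eq:A}
\end{equation}
For $a,b,c>1$ this is a rock--paper--scissors game in which each strategy's payoffs for a loss, a draw and a win form a geometric progression. In homogeneous coordinates the map is
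\begin{equation}
F[x_1:x_2:x_3] = \Big[ x_1\big(x_1 + \tfrac{x_2}{a} + a x_3\big) : x_2\big(b x_1 + x_2 + \tfrac{x_3}{b}\big) : x_3\big(\tfrac{x_1}{c} + c x_2 + x_3\big) \Big].
\label{eq:F}
\end{equation}
The boundary $\partial\Delta$ is a heteroclinic cycle $\be_1 \to \be_2 \to \be_3 \to \be_1$. We call a periodic solution in the interior of $\Delta$ {\em single-round} if, over one period, the index of its largest coordinate goes once around this cycle.

Throughout the paper we fix a real number $q \ge 10^9$ and consider the two cases
\begin{equation}
\text{(I)} \quad (a,b,c) = \big(q^{9}, q^{36}, q^{7}\big), \qquad\qquad
\text{(II)} \quad (a,b,c) = \big(q^{4}, q^{11}, q^{2}\big).
\label{eq:cases}
\end{equation}
The principal minors of $A$ are $1$, $1-\frac ba$, $1-\frac cb$, $1-\frac ac$, and $\det A = abc + \frac{1}{abc} + 1 - \frac ba - \frac cb - \frac ac$. None of them vanishes near \eqref{eq:cases}. So the three components of \eqref{eq:F} have no common zero, and $F$ is a holomorphic endomorphism of $\PP^2(\C)$ of degree two.

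Recall that the Fatou set is the largest open set on which the iterates form a normal family. One of its components is {\em wandering} if it is not eventually periodic.

\subsection{Explicit examples}

\begin{theorem}
\label{th:explicit}
There are neighbourhoods $\mathcal{S}, \mathcal{W} \subset \C^3$ of the parameter values {\rm (I)} and {\rm (II)}, respectively, with the following properties.
\begin{enumerate}
\item[\rm (a)] If $(a,b,c) \in \mathcal{S}$, then $F$ has an asymptotically stable periodic solution of least period $3k+23$ for every integer $k \ge 0$. For real parameters these solutions are single-round and converge to $\partial\Delta$ as $k \to \infty$.
\item[\rm (b)] If $(a,b,c) \in \mathcal{W}$, then $F$ has a wandering Fatou component.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:explicit} is proved in \S\ref{sec:proofExplicit}. Taking $q = 10^9$ gives two specific maps with rational coefficients.

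The form of \eqref{eq:A} matters for the following reason. Near $\be_2$ the coordinate $x_1$ is divided by $a$ at each iterate, and near $\be_3$ it is multiplied by $a$. The other coordinates behave similarly. Thus $k$ additional iterates near each of the three vertices cancel exactly, for all values of the parameters.

\subsection{A necessary and sufficient condition for infinite coexistence}

Given a $C^1$ function $g : \Delta \to \R^3$, define
\begin{equation}
F_g(x)_i = \frac{x_i (Ax)_i \,e^{g_i(x)}}{\sum_j x_j (Ax)_j \,e^{g_j(x)}}.
\label{eq:Fg}
\end{equation}
Every map that is $C^2$-close to $F$ and leaves each edge of $\Delta$ invariant has this form, with $g$ small in the $C^1$ norm $\|g\|$. The vertex $\be_i$ is a saddle with eigenvalues $e^{u_i}$ and $e^{-w_i}$, where
\begin{equation}
u_i = \ln A_{i+1,i} + g_{i+1}(\be_i) - g_i(\be_i), \qquad
w_i = -\ln A_{i-1,i} - g_{i-1}(\be_i) + g_i(\be_i).
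\label{eq:uw}
\end{equation}
Let
\[
\rho = \frac{w_1 w_2 w_3}{u_1 u_2 u_3}.
\]
When $g=0$ we have $w_i = u_{i+1}$ for each $i$, so $\rho = 1$.

\begin{theorem}
\label{th:codim}
Let $A$ be given by {\rm (I)}. There exist $\delta, \kappa > 0$ such that the following hold whenever $\|g\| \le \delta$.
\begin{enumerate}
\item[\rm (a)] If $\rho = 1$, then $F_g$ has an infinite sequence of asymptotically stable single-round periodic solutions converging to $\partial\Delta$.
\item[\rm (b)] If $\rho \ne 1$, then $F_g$ has at least $\kappa/|\rho-1|$ asymptotically stable single-round periodic solutions, but some neighbourhood of $\partial\Delta$ contains no periodic solution other than the vertices.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:codim} is proved in \S\ref{sec:proofCodim}. The single equation $\rho = 1$ is the analogue of the neutral saddle condition of \cite{MMS21}, and no second equation is needed. Also, $K$ attractors coexist throughout the region $|\rho - 1| \le \kappa/K$. We stress that the codimension is counted among maps with invariant edges, which is the natural class for population models.

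\subsection{Polynomial maps}

\begin{theorem}
\label{th:poly}
There are two polynomial maps of the plane with rational coefficients, both extending holomorphically to $\PP^2(\C)$, such that the first has a real asymptotically stable periodic solution of least period $3k+23$ for every $k \ge 0$, and the second has a wandering Fatou component.
\end{theorem}

Theorem~\ref{th:poly} is proved in \S\ref{sec:proofPoly}.

\section{A piecewise-linear approximation}
\label{sec:PWL}

From now on $A$ is given by (I) or (II). Write $A_{ij} = q^{E_{ij}}$ and $h = \ln q$.

We use logarithmic coordinates $\xi$, representing the point $[e^{\xi_1}:e^{\xi_2}:e^{\xi_3}]$. They belong to the space $V = \C^3/\C(1,1,1)$, or to its real part, with the norm
\[
\|\xi\| = \max_{i,j} |\xi_i - \xi_j|.
\]
They are local coordinates on every ball of radius $\frac12$. In these coordinates $F$ is $\xi_i \mapsto \xi_i + \ln \sum_j e^{hE_{ij} + \xi_j}$. Putting $\xi = hp$ with $p$ real, and keeping only the largest term of each sum, gives the piecewise-linear map
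\[
T(p)_i = p_i + \max_j \,(E_{ij} + p_j).
\]
With $(a,b,c) = (q^\alpha,q^\beta,q^\gamma)$ this reads
\begin{equation}
T(p) = \begin{bmatrix}
p_1 + \max(p_1,\ p_2 - \alpha,\ p_3 + \alpha) \\
p_2 + \max(p_1 + \beta,\ p_2,\ p_3 - \beta) \\
p_3 + \max(p_1 - \gamma,\ p_2 + \gamma,\ p_3)
\end{bmatrix}.
\label{eq:T}
\end{equation}

We say $p$ has {\em type} $J = (j_1,j_2,j_3)$ if, for each $i$, the $j_i$-th argument of the $i$-th maximum exceeds the other two by at least $1$. Then $T(p) = M_J p + E_J$, where
\[
(M_J \xi)_i = \xi_i + \xi_{j_i}, \qquad (E_J)_i = E_{i j_i}.
\]

\begin{lemma}
\label{le:M}
As linear maps of $V$, the $M_J$ have the following properties.
\begin{enumerate}
\item[\rm (i)] $\|M_J\| \le 2$, and $M_{(i,i,i)}$ is the identity.
\item[\rm (ii)] If $j$ does not occur in $J$, then $M_J \be_j = \be_j$.
\item[\rm (iii)] $M_{(2,1,2)} M_{(3,1,1)} = 0$.
\end{enumerate}
\end{lemma}

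\begin{proof}
Parts (i) and (ii) follow from the definition. For (iii), the vector $M_{(3,1,1)}\xi = (\xi_1+\xi_3,\ \xi_2+\xi_1,\ \xi_3+\xi_1)$ has equal first and third entries. If $\eta_1 = \eta_3$, then $M_{(2,1,2)}\eta = (\eta_1+\eta_2,\ \eta_2+\eta_1,\ \eta_3+\eta_2)$ is a multiple of $(1,1,1)$.
\end{proof}

Part (iii) is the source of stability. An orbit that has type $(3,1,1)$, lingers near $\be_1$, and then has type $(2,1,2)$, forgets all small perturbations made earlier. Table~\ref{tb:orbits} gives such an orbit $p^0,\ldots,p^{23}$ for each case.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|>{\raggedright\arraybackslash}p{5.7cm}|>{\raggedright\arraybackslash}p{5.7cm}|}
\hline
block & type & (I): $(\alpha,\beta,\gamma) = (9,36,7)$ & (II): $(\alpha,\beta,\gamma) = (4,11,2)$ \\
\hline
$I_2$ & $(2,2,2)$ & $(-45,0,-52)$, $(-54,0,-45)$, $(-63,0,-38)$, $(-72,0,-31)$, $(-81,0,-24)$ & $(-15,0,-17)$, $(-19,0,-15)$, $(-23,0,-13)$, $(-27,0,-11)$, $(-31,0,-9)$ \\
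\cline{2-4}
 & $(3,2,2)$ & $(-90,0,-17)$, $(-98,0,-10)$, $(-99,0,-3)$, $(-93,0,4)$ & $(-35,0,-7)$, $(-38,0,-5)$, $(-39,0,-3)$, $(-38,0,-1)$, $(-35,0,1)$ \\
\cline{2-4}
 & $(3,2,3)$ & $(-80,0,11)$, $(-60,0,22)$ & $(-30,0,3)$, $(-23,0,6)$ \\
\hline
$I_3$ & $(3,3,3)$ & $(-73,-44,0)$ & $(-25,-12,0)$ \\
\cline{2-4}
 & $(3,1,3)$ & $(-64,-80,0)$, $(-55,-108,0)$, $(-46,-127,0)$, $(-37,-137,0)$, $(-28,-138,0)$, $(-19,-130,0)$, $(-10,-113,0)$, $(-1,-87,0)$ & $(-21,-23,0)$, $(-17,-33,0)$, $(-13,-39,0)$, $(-9,-41,0)$, $(-5,-39,0)$, $(-1,-33,0)$ \\
\cline{2-4}
 & $(3,1,1)$ & $(8,-52,0)$ & $(3,-23,0)$ \\
\hline
$I_1$ & $(1,1,1)$ & $(0,-25,-16)$ & $(0,-16,-6)$, $(0,-5,-8)$ \\
\cline{2-4}
 & $(2,1,2)$ & $(0,11,-23)$ & $(0,6,-10)$ \\
\hline
\multicolumn{2}{|c|}{$p^{23}$} & $(-45,0,-52)$ & $(-15,0,-19)$ \\
\hline
\end{tabular}
\caption{The points $p^0,\ldots,p^{23}$, in order, modulo multiples of $(1,1,1)$.}
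\label{tb:orbits}
\end{table}

Let $J_m$ be the type listed for $p^m$. The table divides $\{0,\ldots,22\}$ into three consecutive blocks $I_2, I_3, I_1$, and we let $m_i$ be the first element of $I_i$. Put $\nu = 0$ in case (I) and $\nu = 1$ in case (II).

\begin{lemma}
\label{le:orbit}
For $0 \le m \le 22$, the point $p^m$ has type $J_m$ and $T(p^m) = p^{m+1}$. Moreover:
\begin{enumerate}
\item[\rm (i)] $p^{23} = p^0 - \nu\gamma\,\be_3$.
\item[\rm (ii)] $J_{m_i} = (i,i,i)$, and $i-1$ does not occur in $J_m$ for $m \in I_i$.
\item[\rm (iii)] At most $16$ of the $J_m$ are not of the form $(i,i,i)$.
\item[\rm (iv)] The largest entry of $p^m$ exceeds the others by at least $1$. Its index is $i$ for $m = m_i$, and as $m$ runs through $I_i$ the index changes once, to $i+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute each entry of the table into \eqref{eq:T}. For example, in case (I) at $p^{20} = (8,-52,0)$ the arguments of the three maxima are $(8,-61,9)$, $(44,-52,-36)$ and $(1,-45,0)$. So the type is $(3,1,1)$ and the image is $(17,-8,1)$, which equals $(0,-25,-16)$ in $V$. Statements (i)--(iv) are read from the table.
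\end{proof}

\section{The return maps}
\label{sec:return}

\subsection{A contraction lemma}

Let $\varepsilon = 2^{-20}$. The constants in the next lemma do not depend on the number of maps.

\begin{lemma}
\label{le:contraction}
Let $Z_0,\ldots,Z_n \in V$, and let $M_0,\ldots,M_{n-1}$ be linear maps of norm at most $2$, of which at most $16$ differ from the identity. Suppose that for some $l_0 < n-1$ we have $M_{n-1} M_{l_0} = 0$, and that $M_l$ is the identity for $l_0 < l < n-1$. Suppose
\[
\Phi_l(\xi) = Z_{l+1} + M_l(\xi - Z_l) + R_l(\xi) \qquad \text{for } \|\xi - Z_l\| \le \tfrac12,
\]
where $R_l$ is $C^1$, both $\|R_l\|$ and $\|\rD R_l\|$ are bounded by $\varepsilon_l$, and $\sum_l \varepsilon_l \le \varepsilon$. Then the compositions $\Psi_l = \Phi_{l-1} \circ \cdots \circ \Phi_0$ are defined on the ball $\|\xi - Z_0\| \le 4\varepsilon$, and there
\[
\|\Psi_l - Z_l\| \le \tfrac12, \qquad \|\rD\Psi_l\| \le 2^{17}, \qquad
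\|\Psi_n - Z_n\| \le 2\varepsilon, \qquad \|\rD\Psi_n\| \le \tfrac12 .
\]
\end{lemma}

\begin{proof}
As long as $\Psi_l$ is defined,
\begin{equation}
\Psi_l(\xi) - Z_l = M_{l-1}\cdots M_0(\xi - Z_0) + \sum_{j<l} M_{l-1}\cdots M_{j+1} R_j\big(\Psi_j(\xi)\big).
\label{eq:variation}
\end{equation}
The norm of \eqref{eq:variation} is at most $2^{16}(4\varepsilon + \varepsilon) < \frac12$, so by induction all the $\Psi_l$ are defined. When $l = n$, the first term and the terms with $j < l_0$ vanish. Each remaining $R_j$ is multiplied by $M_{n-1}$ or by the identity. Hence $\|\Psi_n - Z_n\| \le 2\varepsilon$.

Next expand $\rD\Psi_l$, which is the product of the matrices $M_j + \rD R_j$. This gives
\[
\|\rD\Psi_l - M_{l-1}\cdots M_0\| \le 2^{16}\Big( \prod_j (1+\varepsilon_j) - 1 \Big) \le 2^{17}\varepsilon = \tfrac18 .
\]
Both derivative bounds follow, because $M_{n-1}\cdots M_0 = 0$.
\end{proof}

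\subsection{Real and complex perturbations}

We treat two classes of perturbations together. In the {\em real case}, $g \in C^1(\Delta,\R^3)$ and $\xi$ is real.

For the {\em complex case}, let $H = \{x \in \C^3 \mid x_1+x_2+x_3=1\}$, and let $D$ be the set of $x \in H$ for which each $x_i$ is zero or satisfies $|\arg x_i| \le \frac12$. This set is compact and convex, and it contains $\Delta$. Write $Q(x) = x^{\sf T} A x$. Since $A$ is positive, we have $(Ax)_i \ne 0$ and $\operatorname{Re} Q > 0$ on $D$. Fix a compact convex neighbourhood $\cN$ of $D$ in $H$ on which these conditions still hold. We take $g$ to be holomorphic near $\cN$, and $\|g\|$ to be its $C^1$ norm on $\cN$. We read \eqref{eq:Fg} in homogeneous coordinates, and define $u_i, w_i \in \C$ by \eqref{eq:uw}.

In both cases we write $x(\xi)_i = e^{\xi_i}/\sum_j e^{\xi_j}$, and define the balls
\[
B_j = \big\{ \xi \ \big|\ \|\xi - (h p^0 - j u_2 \be_3)\| \le 4\varepsilon \big\}, \qquad j = 0,1,2,\ldots.
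\]

\begin{proposition}
\label{pr:return}
There exists $\delta > 0$ with the following property. Suppose $\|g\| \le \delta$, and let $k_1,k_2,k_3 \ge 0$ be integers with
\begin{equation}
\sum_{i=1}^3 |k_i w_i - k_{i+1} u_{i+1}| \le \delta.
\label{eq:mismatch}
\end{equation}
Let $n = 23 + k_1 + k_2 + k_3$. Then, in logarithmic coordinates, $F_g^n$ maps $B_{k_2}$ into the interior of $B_{k_2+\nu}$, with derivative of norm at most $\frac12$. The intermediate iterates have derivatives of norm at most $2^{17}$, and stay within distance $\frac12$ of the points \eqref{eq:local}--\eqref{eq:global} below.
\end{proposition}

\begin{proof}
The letter $C$ denotes constants that depend only on $q$ and $\cN$. We take $\delta$ small enough that $\operatorname{Re} u_i, \operatorname{Re} w_i \ge \ln 2$. By \eqref{eq:uw}, $|\operatorname{Im} u_i|, |\operatorname{Im} w_i| \le 2\delta$.

\step{1}{Insert additional iterates near the vertices.}
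For $i = 2,3,1$ in turn, list the $k_i$ {\em local points}
\begin{equation}
h p^{m_i} - (k_i - t) u_i \be_{i+1} - t w_i \be_{i-1}, \qquad t = 0,\ldots,k_i-1,
\label{eq:local}
\end{equation}
followed by the {\em global points}
\begin{equation}
h p^m - k_i w_i \be_{i-1}, \qquad m \in I_i .
\label{eq:global}
\end{equation}
This defines $Z_0,\ldots,Z_{n-1}$, and $Z_0$ is the centre of $B_{k_2}$. Let $Z_n$ be the centre of $B_{k_2+\nu}$.

To a local point we attach the type $(i,i,i)$ and the translation by $u_i \be_{i+1} - w_i \be_{i-1}$. To a global point we attach the type $J_m$ and the affine map $\xi \mapsto M_{J_m}\xi + hE_{J_m}$.

By Lemmas~\ref{le:M}(ii) and \ref{le:orbit}(ii), each of these affine maps sends its point exactly to the next one, except at the end of a block. At the end of block $i$ it misses by $(k_{i+1}u_{i+1} - k_i w_i)\be_{i-1}$. By Lemma~\ref{le:orbit}(i), the last map has the additional error $\nu(u_2 - \ln c)\be_3$. By \eqref{eq:uw} and \eqref{eq:mismatch}, the norms of all these errors sum to at most $3\delta$.

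Give each global point the weight $\omega = 2$, and each local point the weight $\omega = 2^{-(k_i-t)} + 2^{-t}$. The total weight is at most $46 + 9 = 55$.

\step{2}{Estimate the terms omitted by $T$.}
Let $\xi$ be within distance $\frac12$ of a point $Z_l$ of type $J$ and weight $\omega$. There $F_g$ is represented by
\begin{equation}
\Phi_l(\xi)_i = (M_J\xi + hE_J)_i + \ln\big(1 + \theta_i(\xi)\big) + g_i\big(x(\xi)\big),
\label{eq:Phi}
\end{equation}
where
\[
\theta_i(\xi) = \sum_{j \ne j_i} q^{E_{ij} - E_{i j_i}} e^{\xi_j - \xi_{j_i}} .
\]
At $\xi = hp^m$ each of the two terms of $\theta_i$ is at most $1/q$, by the definition of type. In \eqref{eq:local}--\eqref{eq:global} we have only lowered coordinates whose indices do not occur in $J$. So at $Z_l$ the moduli of the two terms sum to at most $\omega/q$, and at $\xi$ they sum to at most $e^{1/2}\omega/q \le 2\omega/q$.

It follows that $|\theta_i|$ and $\|\rD\theta_i\|$ are at most $2\omega/q$. Hence $\ln(1+\theta_i)$ and its derivative are bounded by $4\omega/q$. The vector with these three components, and its derivative, are then bounded in $V$ by $8\omega/q$. Summing over $l$ gives at most $440/q < \varepsilon/2$.

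\step{3}{Estimate the perturbation.}
In the complex case we must first check that $x(\xi) \in \cN$. Let $\xi'$ be the point obtained from $\xi$ by replacing $u_i$ and $w_i$ with their real parts in the formula for $Z_l$. Then $|\operatorname{Im}(\xi'_i - \xi'_j)| \le \frac12$ for all $i,j$, so $x(\xi') \in D$.

Normalise $\xi$ and $\xi'$ so that a coordinate which has not been lowered is zero. Then $|e^{\xi'_j}| \le C$ for all $j$, and $|\sum_j e^{\xi'_j}| \ge \cos\frac12$. If the $j$-th coordinate has been lowered by $s u_i$ or $s w_i$, with $s \ge 0$, then
\[
|e^{\xi_j} - e^{\xi'_j}| \le C\, 2^{-s} s\, \delta \le C\delta .
\]
Thus $|x(\xi) - x(\xi')| \le C\delta$, and $x(\xi) \in \cN$ if $\delta$ is small.

In both cases $\partial x_j/\partial \xi_r = x_j(\delta_{jr} - x_r)$, where $\delta_{jr}$ is the Kronecker symbol. So near a global point $g \circ x$ and its derivative are bounded by $C\delta$. Near a local point of block $i$ we have $|x(\xi) - \be_i| \le C\omega$, and therefore $\|\rD x\| \le C\omega$. So there $g \circ x - g(\be_i)$ and its derivative are bounded by $C\delta\omega$. Finally, by \eqref{eq:uw},
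\[
hE_{(i,i,i)} + g(\be_i) = u_i\be_{i+1} - w_i\be_{i-1} \quad \text{in } V,
\]
which is the translation attached to a local point.

\step{4}{Apply the contraction lemma.}
Steps 1--3 put $\Phi_l$ in the form of Lemma~\ref{le:contraction}, with $\sum_l \varepsilon_l \le \varepsilon/2 + C\delta$. This is at most $\varepsilon$ if $\delta$ is small. Let $l_0$ be the index of the point of type $(3,1,1)$. It is followed only by points of type $(1,1,1)$, and then by the point $Z_{n-1}$ of type $(2,1,2)$. The hypotheses on the linear parts therefore hold by Lemmas~\ref{le:M} and \ref{le:orbit}(iii), and Lemma~\ref{le:contraction} gives the result.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Periodic solutions and wandering components}

\begin{lemma}
\label{le:sinks}
In case {\rm (I)}, under the assumptions of Proposition~\ref{pr:return}, $F_g$ has an asymptotically stable periodic solution of least period $n$. If $g$ is real on $\Delta$, this solution is single-round, and its distance from $\partial\Delta$ tends to zero uniformly as $\min_i k_i \to \infty$.
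\end{lemma}

\begin{proof}
Here $\nu = 0$, so $F_g^n$ is a contraction of $B_{k_2}$. Its fixed point is asymptotically stable. If $g$ is real on $\Delta$, the real part of $B_{k_2}$ is invariant, so the fixed point lies in the interior of $\Delta$.

By Lemma~\ref{le:orbit}(iv), the coordinates lowered in \eqref{eq:local}--\eqref{eq:global} are never the largest. Since also $e^{1/2} < q$, the coordinate of largest modulus at each point of the solution has the same index as that of the corresponding $p^m$. Over the $n$ iterates this index goes once around the cycle $2,3,1,2$. So the least period is $n$, and a real solution is single-round.

Lastly, each point \eqref{eq:local}--\eqref{eq:global} has a coordinate whose real part has been lowered by at least $\frac12 k_i \ln 2$, and a coordinate that has not been lowered. This gives the convergence to $\partial\Delta$.
\end{proof}

\begin{lemma}
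\label{le:wandering}
In case {\rm (II)}, suppose $G$ is an endomorphism of $\PP^2(\C)$ that equals $F_g$ on $\cN$, where $g$ is holomorphic, $\|g\| \le \delta$, and $w_i = u_{i+1}$ for each $i$. Then $G$ has a wandering Fatou component.
\end{lemma}

\begin{proof}
Proposition~\ref{pr:return} applies with $k_1=k_2=k_3=j$ for every $j \ge 0$. Let $W_j \subset \PP^2(\C)$ be the open set represented by the interior of $B_j$, and let $n_j = \sum_{i<j}(3i+23)$. Then $G^{n_j - n_i}(W_i) \subset W_j$ for $i<j$.

Any iterate on $B_j$ is a composition of complete returns and at most one partial return. So its derivative in logarithmic coordinates has norm at most $2^{17}$. The projection from $V$ to $\PP^2(\C)$ is Lipschitz for the Fubini--Study metric. The iterates are thus equicontinuous on $W_j$, and $W_j$ lies in a Fatou component $U_j$. Since $G^{n_j}(U_0) \subset U_j$, it suffices to show that the $U_j$ are distinct.

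Suppose $U_i = U_j$ with $i<j$, and let $p = n_j - n_i$. Choose a subsequence of the maps $G^{n_l - n_i}$ that converges locally uniformly on $U_i$ as $l \to \infty$. Each return halves distances, so the limit is a constant $z$ on $W_i$. By the identity theorem it equals $z$ on all of $U_i$. For $x \in W_i$ we have $G^p(x) \in W_j \subset U_i$, and so
\[
G^p(z) = \lim G^{n_l - n_i}\big(G^p(x)\big) = z .
\]

On the other hand, fix $t \ge 0$. For $l>t$, the point $G^{n_l - n_i + t}(x)$ lies within distance $\frac12$ of the local point $hp^0 - (l-t)u_2\be_3 - t w_2 \be_1$. Letting $l \to \infty$ shows that
\[
G^t(z) = [\zeta_t : 1 : 0], \qquad 0 < |\zeta_t| \le C\,2^{-t}.
\]
Hence $z$ is not periodic, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:explicit}}
\label{sec:proofExplicit}

Let $A'$ be the matrix \eqref{eq:A} with complex parameters $(a',b',c')$ close to (I) or (II). Its replicator map equals $F_g$ on $\cN$, where
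\[
g_i(x) = \ln \frac{(A'x)_i}{(Ax)_i}.
\]
As $A' \to A$, this function is holomorphic near $\cN$ and $\|g\| \to 0$. By \eqref{eq:uw},
\[
w_1 = u_2 = \ln c', \qquad w_2 = u_3 = \ln a', \qquad w_3 = u_1 = \ln b'.
\]
So the left side of \eqref{eq:mismatch} is zero whenever $k_1 = k_2 = k_3 = k$. Part (a) now follows from Lemma~\ref{le:sinks}, and part (b) from Lemma~\ref{le:wandering}. \qed

\subsection{Proof of Theorem \ref{th:codim}}
\label{sec:proofCodim}

\step{1}{Count solutions of \eqref{eq:mismatch}.}
Let $\delta$ be as in Proposition~\ref{pr:return}, and let $U$ bound all $u_i$ and $w_i$ for $\|g\| \le \delta$. Fix an integer $m \ge 3$ with $4U/m \le \delta/2$. For each integer $k_1 \ge 0$ put
\[
t_2 = \frac{k_1 w_1}{u_2}, \qquad t_3 = \frac{k_1 w_1 w_2}{u_2 u_3}.
\]
Then $k_1 w_1 = t_2 u_2$, $t_2 w_2 = t_3 u_3$, and $t_3 w_3 - k_1 u_1 = k_1 u_1(\rho-1)$.

Divide the unit square into $m^2$ equal squares. For at least $(N+1)/m^2$ values $k_1 \in \{0,\ldots,N\}$, the fractional parts of $(t_2,t_3)$ lie in a common square. Subtract the smallest of these values from each of them. This gives at least $(N+1)/m^2$ values $k_1 \in \{0,\ldots,N\}$ for which $t_2$ and $t_3$ are within $1/m$ of integers $k_2, k_3 \ge 0$. For these, the left side of \eqref{eq:mismatch} is at most
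\[
\frac{4U}{m} + N U |\rho - 1| .
\]
So Lemma~\ref{le:sinks} applies provided $N|\rho-1| \le \delta/(2U)$. The resulting periods are distinct, because $k_2$ and $k_3$ are non-decreasing in $k_1$.

If $\rho=1$ then $N$ is arbitrary, and $k_2,k_3 \to \infty$ as $k_1 \to \infty$. This proves (a). If $\rho \ne 1$, take the largest admissible $N$. This gives the lower bound in (b) with $\kappa = \delta/(2Um^2)$.

\step{2}{Show that $\rho = 1$ is necessary.}
This is the usual averaging argument for heteroclinic cycles; compare \cite{HoSi98}. Write $F_g(x)_i = x_i f_i(x)$, with $f_i$ continuous and positive. On the edge from $\be_i$ to $\be_{i+1}$ we have $(Ax)_{i+1}/(Ax)_i \ge \min(a,b,c)$. We may assume $e^{2\delta} < \min(a,b,c)$, so $f_{i+1}/f_i$ is greater than a constant larger than $1$ on this edge. Hence every orbit in $\partial\Delta$ converges to a vertex. Every invariant probability measure on $\partial\Delta$ is therefore carried by the vertices.

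Suppose every neighbourhood of $\partial\Delta$ contains a periodic solution other than a vertex. These solutions lie in the interior of $\Delta$, so each $\ln f_j$ has average zero along them. A weak limit of their uniform measures is invariant and carried by $\partial\Delta$. Let $s_i$ be the mass it gives to $\be_i$.

The values of $\ln f_j$ at $\be_{j-1}$, $\be_j$, $\be_{j+1}$ are $u_{j-1}$, $0$, $-w_{j+1}$. Thus $s_{j-1}u_{j-1} = s_{j+1}w_{j+1}$ for each $j$. Since the $s_i$ sum to $1$, these equations force all of them to be positive. Multiplying the three equations gives $\rho = 1$. \qed

\subsection{Proof of Theorem \ref{th:poly}}
\label{sec:proofPoly}

Take $q = 10^9$ and write $L_i = (Ax)_i$. On $H$ we have
\[
F(x)_i = x_i\Big(1 + \frac{L_i - Q}{Q}\Big), \qquad Q(\be_j) = 1 .
\]
Since $\operatorname{Re} Q > 0$ on the compact set $\cN$, there is a positive integer $K$ with $|1 - Q/K| < 1$ on $\cN$. The function
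\[
S_n = \frac{1 - (1-Q)(1-Q/K)^n}{Q}
\]
is a polynomial in $Q$ with rational coefficients, as the numerator vanishes at $Q=0$. It equals $1$ at the vertices, and it converges to $1/Q$ uniformly near $\cN$ as $n \to \infty$. Define
\[
P_i(x) = x_i\big(1 + (L_i - Q) S_n\big) + \eta\big( (x_i x_{i+1})^d - (x_{i-1}x_i)^d \big).
\]
Here $d \ge 2$ is not divisible by $3$, the integer $2d$ exceeds the degree of the first term, and $\eta > 0$ is rational.

On $H$ we have $\sum_i x_i(L_i - Q) = 0$, so $\sum_i P_i = 1$. Thus $P$ is a polynomial self-map of the plane $H$, with rational coefficients.

Choose $n$ large, then $d$, and then $\eta$ small. The polynomial $P_i/x_i$ is then as close as we like to $L_i/Q$ near $\cN$, and the two agree at the vertices. Hence $P = F_g$ on $\cN$, where $g_i = \ln\big(Q P_i/(x_i L_i)\big)$ is holomorphic, is real on $\Delta$, and vanishes at the vertices. By the Cauchy estimates we can ensure $\|g\| \le \delta$. By \eqref{eq:uw} we still have $w_i = u_{i+1}$.

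It remains to check that $P$ extends to $\PP^2(\C)$. We need its terms of degree $2d$ to have no common zero on the line at infinity, $x_1+x_2+x_3=0$. At such a zero,
\[
(x_1x_2)^d = (x_2x_3)^d = (x_3x_1)^d .
\]
If one coordinate vanishes then so does a second, and hence the third, which is impossible. Otherwise $x_1^d = x_2^d = x_3^d$. Three numbers of equal modulus with sum zero have primitive cube roots of unity as their ratios. So $3$ divides $d$, contrary to our choice.

The theorem now follows from Lemma~\ref{le:sinks} in case (I) and Lemma~\ref{le:wandering} in case (II). \qed

\section{Conclusions}
\label{sec:conc}

We have shown that infinite coexistence and wandering domains both occur for quadratic maps of the projective plane with rational coefficients. Two features are responsible. The relation $w_i = u_{i+1}$ allows one excursion around the heteroclinic cycle to be lengthened by any number of iterates at each vertex. Two particular iterates of the excursion erase small perturbations, so the contraction is uniform in this length. If the excursion closes up, as in case (I), we obtain infinitely many attractors. If it ends one step deeper, as in case (II), we obtain a wandering component.

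\subsection{Open problems}

The bound $q \ge 10^9$ comes from crude estimates, and it would be interesting to locate both phenomena at moderate payoffs. Our polynomial examples have very high degree, and we do not know whether degree two is possible for polynomial maps over $\mathbb{Q}$. Finally, the method depends on invariant lines. It does not decide whether a H\'enon map with algebraic coefficients can have infinitely many attractors, nor whether the generalised H\'enon map studied in \cite{Mu22} has a globally resonant homoclinic tangency.

\begin{thebibliography}{99}\small

\bibitem{ARS02} P.~Ashwin, A.M.~Rucklidge and R.~Sturman. Infinities of stable periodic orbits in systems of coupled oscillators. {\em Phys. Rev. E}, 66:035201, 2002.

\bibitem{AsBo} M.~Astorg and L.~Boc Thaler. Dynamics of skew-products tangent to the identity. arXiv:2204.02644.

\bibitem{ABDPR} M.~Astorg, X.~Buff, R.~Dujardin, H.~Peters and J.~Raissy. A two-dimensional polynomial mapping with a wandering Fatou component. {\em Ann. of Math.}, 184:263--313, 2016.

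\bibitem{BMP} M.~Benedicks, M.~Martens and L.~Palmisano. Newhouse laminations. arXiv:1811.00617.

\bibitem{Be16} P.~Berger. Generic family with robustly infinitely many sinks. {\em Invent. Math.}, 205:121--172, 2016.

\bibitem{BeBi23} P.~Berger and S.~Biebler. Emergence of wandering stable components. {\em J. Amer. Math. Soc.}, 36:397--482, 2023.

\bibitem{Bu97} G.T.~Buzzard. Infinitely many periodic attractors for holomorphic maps of 2 variables. {\em Ann. of Math.}, 145:389--417, 1997.

\bibitem{Ch96} T.~Chawanya. Infinitely many attractors in game dynamics system. {\em Prog. Theor. Phys.}, 95:679--684, 1996.

\bibitem{Ch79} B.V.~Chirikov. A universal instability of many-dimensional oscillator systems. {\em Phys. Rep.}, 52:263--379, 1979.

\bibitem{DGGL} A.~Delshams, M.S.~Gonchenko, S.V.~Gonchenko and J.T.~L\'azaro. Mixed dynamics of 2-dimensional reversible maps with a symmetric couple of quadratic homoclinic tangencies. arXiv:1412.1128.

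\bibitem{GaTr83} J.-M.~Gambaudo and C.~Tresser. Simple models for bifurcations creating horseshoes. {\em J. Stat. Phys.}, 32:455--476, 1983.

\bibitem{Ga98} E.A.~Gavosto. Attracting basins in $\PP^2$. {\em J. Geom. Anal.}, 8:433--440, 1998.

\bibitem{GoSh05} S.V.~Gonchenko and L.P.~Shilnikov. On two-dimensional area-preserving maps with homoclinic tangencies that have infinitely many generic elliptic periodic points. {\em J. Math. Sci.}, 128:2767--2773, 2005.

\bibitem{HoSi98} J.~Hofbauer and K.~Sigmund. {\em Evolutionary Games and Population Dynamics}. Cambridge University Press, 1998.

\bibitem{MPT} M.~Martens, L.~Palmisano and Z.~Tao. Newhouse laminations of polynomials on $\C^2$. arXiv:2001.07251.

\bibitem{Mu22} S.S.~Muni. {\em Globally resonant homoclinic tangencies}. PhD thesis, Massey University. arXiv:2206.08630.

\bibitem{MMS21} S.S.~Muni, R.I.~McLachlan and D.J.W.~Simpson. Homoclinic tangencies with infinitely many asymptotically stable single-round periodic solutions. arXiv:2006.01405.

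\bibitem{MMS22} S.S.~Muni, R.I.~McLachlan and D.J.W.~Simpson. Unfolding globally resonant homoclinic tangencies. arXiv:2108.07476.

\bibitem{Ne74} S.E.~Newhouse. Diffeomorphisms with infinitely many sinks. {\em Topology}, 13:9--18, 1974.

\bibitem{Ne79} S.E.~Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. {\em Publ. Math. IH\'ES}, 50:101--151, 1979.

\bibitem{Si14} D.J.W.~Simpson. Sequences of periodic solutions and infinitely many coexisting attractors in the border-collision normal form. {\em Int. J. Bifurcation Chaos}, 24:1430018, 2014.

\bibitem{Su85} D.~Sullivan. Quasiconformal homeomorphisms and dynamics I. {\em Ann. of Math.}, 122:401--418, 1985.

\bibitem{TTMS96} T.~Tokihiro, D.~Takahashi, J.~Matsukidaira and J.~Satsuma. From soliton equations to integrable cellular automata through a limiting procedure. {\em Phys. Rev. Lett.}, 76:3247--3250, 1996.

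\bibitem{We91} F.J.~Weissing. Evolutionary stability and dynamic stability in a class of evolutionary normal form games. In R.~Selten, editor, {\em Game Equilibrium Models I}, pages 29--97. Springer, 1991.

\end{thebibliography}

\end{document}
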